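# The kernel of the specialization homomorphism for curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** The tame fundamental group of a hyperbolic curve in characteristic $p$ is a quotient of the fundamental group of a curve of the same type in characteristic zero. We determine the kernel up to isomorphism, for every such curve over every algebraically closed field. For affine curves over $\overline{\mathbf F}_p$ we also find the exact number of elements needed to generate it as a normal subgroup.

## Introduction

**1.** Let $k$ be an algebraically closed field of characteristic $p>0$ and $X$ a smooth projective connected curve of genus $g$ over $k$. Let $S\subset X$ be a set of $n$ points, the *cusps*, with $2g-2+n>0$, and put $U=X-S$. Write $\Pi$ for the tame fundamental group of $U$ and $\gamma$ for the $p$-rank of $X$. Write $\Gamma$ for the profinite completion of the fundamental group of a Riemann surface of type $(g,n)$.

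The central theorem of SGA 1 ([1], X 3.9 and XIII 2.12) gives a surjection
$$\mathrm{sp}\colon\Gamma\to\Pi$$
which is bijective on maximal prime-to-$p$ quotients. Its kernel $N$ is left undetermined there (IX 5.7, X 2.8). We prove the following.

(a) *The group $N$ is isomorphic to the kernel of the map from the free profinite group of countably infinite rank to its maximal prime-to-$p$ quotient* (Theorem 2.1). Thus its isomorphism class depends only on $p$.

(b) *Let $n\ge1$ and $k=\overline{\mathbf F}_p$, so that $\Gamma$ is free of rank $d=2g+n-1$. The least number of elements generating $N$ as a closed normal subgroup is $d-1$ if $\gamma>0$, and $d$ if $\gamma=0$* (Theorem 5.2).

The geometric fact behind (b) is:

(c) *Every affine hyperbolic curve over $\overline{\mathbf F}_p$ has tame coverings for which the ratio of $p$-rank to genus is arbitrarily small* (Theorem 5.1).

**2.** That finitely many relations suffice was proved by Shusterman [12] and Esnault–Shusterman–Srinivas [5]. Their method, based on Lubotzky's formula [8], gives the upper bound in (b). The best lower bound we know of for $g\geq2$ and $\gamma>0$ is $g+n$, which follows from Raynaud's non-ordinary coverings [10]. To our knowledge the exact number was therefore accessible only when $g\le2$ or $\gamma=0$.

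Statement (c) goes in the opposite direction to the theorems of Raynaud [9] and Tamagawa [13], which produce coverings of nearly maximal $p$-rank. Its proof nevertheless rests on their theta divisors. Statement (a) contrasts with Tamagawa's theorem [14] that, over $\overline{\mathbf F}_p$, the quotient $\Pi$ determines $U$ up to finitely many possibilities.

We do not settle the analogue of (b) for all projective curves, or over larger fields; see 5.3.

Sections 1 and 2 prove (a). Sections 3 to 5 prove (b) and (c).

## 0. Results used

Subgroups of profinite groups are closed, homomorphisms are continuous, and generation is topological. We write $O^{p'}(G)$ for the kernel of the map from $G$ to its maximal prime-to-$p$ quotient.

**0.1.** The map $\mathrm{sp}$ is defined by lifting $(X,S)$ to the Witt vectors, and it maps inertia groups onto inertia groups. Tame coverings of $U$ lift as well. Hence, for every open $H\subset\Pi$, the groups $\mathrm{sp}^{-1}(H)$ and $H$ have the same prime-to-$p$ quotients. The dimension of $\mathrm{Hom}(H,\mathbf F_p)$ is the $p$-rank of the projective curve attached to $H$.

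**0.2. Theta divisors** (Raynaud [9]; Tamagawa [13], Theorem 2.5; stated here in Serre-dual form). Let $D$ be an effective divisor of degree $p^f-1$ on $X$. For $M$ in a dense open subset of $\mathrm{Pic}^1(X)$, the iterated Cartier operator
$$C^f\colon H^0(X,\Omega^1\otimes M^{p^f}(-D))\to H^0(X,\Omega^1\otimes M)$$
is bijective.

**0.3. Transvections** (Kantor [7], Theorem II; see also [4]). Let $V$ be a vector space of dimension at least $7$ over $\overline{\mathbf F}_p$. Let $G\subset SL(V)$ be a finite irreducible group generated by transvections. Then one of the following holds:

- $G=SL(V')$ for a form $V'$ of $V$ over a finite field;
- $G$ preserves a nondegenerate bilinear or hermitian form on such a $V'$;
- $p=2$ and $G$ is monomial.

In the last two cases the axis of a transvection of $G$ determines its centre.

**0.4. Normal subgroups.** For a finite simple group $A$, the *$A$-rank* of a profinite group is the largest cardinal $m$ such that $A^m$ is a quotient. By Mel'nikov's theorem ([11], Chapter 8), a nontrivial countably based normal subgroup of infinite index in a nonabelian free profinite group is determined up to isomorphism by its $A$-ranks. By Zalesskii [15], a projective normal subgroup of a profinite surface group is isomorphic to a normal subgroup of a free profinite group.

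**0.5. Relations** (Lubotzky [8]). Let $F$ be a free profinite group of finite rank and $R\ne1$ a normal subgroup. The least number of normal generators of $R$ is the maximum of $1$ and the integers
$$\lceil\dim\mathrm{Hom}_{F/R}(R,M)/\dim M\rceil,$$
where $M$ runs over the finite simple $F/R$-modules.

We also use that $\Pi$ is projective when $n\ge1$ [5].

## 1. Purity on the base: coverings with bad reduction

The theorem of SGA 1 uses purity and Abhyankar's lemma on the curve. Used on the moduli space, the same two tools give a converse.

**Proposition 1.1.** *Let $X$ be a smooth projective connected curve of genus $g\ge2$ over $k$. Let $G$ be a finite group of order divisible by $p$, generated by $g-1$ elements. Then $\pi_1(X)$ has strictly fewer surjections onto $G$ than the surface group of genus $g$.*

*Proof.* The number of surjections can only drop under specialization, and it does not depend on the algebraically closed base field ([1], X 2.4, X 1.8). The moduli space is irreducible [3], so we may suppose that $X$ is the generic curve.

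Take an irreducible stable curve of genus $g$ with one node. Consider its versal deformation over
$$R=W(k)[[t,t_2,\dots,t_{3g-3}]],$$
with local equation $xy=t$ at the node. It is smooth over $B=\operatorname{Spec}R[1/t]$. Its geometric fibre at the generic point $\xi$ of the divisor $p=0$ is a generic curve.

The isomorphism classes of connected $G$-coverings of the geometric fibres form a finite étale covering $E$ of $B[1/p]$ ([1], XIII 2.9). Suppose the two numbers in the statement are equal. Then every connected $G$-covering of the geometric generic fibre is defined over the completed strict henselization of $R$ at $\xi$ ([1], X 2.1). So $E$ is unramified at $\xi$, and by purity ([1], X 3.1) it extends to an étale covering of $B$.

This covering is tame along $t=0$, since that divisor has generic characteristic zero. By Abhyankar's lemma ([1], XIII 5.2), its ramification indices along $t=0$ are prime to $p$.

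On the other hand, a generator of inertia along $t=0$ acts by the Dehn twist about the vanishing cycle [2]. For suitable standard generators $a_i,b_i$, this twist sends $b_g$ to $b_ga_g$ and fixes the others. Define a surjection $\varphi$ onto $G$ as follows: send $a_1,\dots,a_{g-1}$ to generators of $G$, send $a_g$ to an element $c$ of order $p$, and send every $b_i$ to $1$.

The $j$-th twist of $\varphi$ sends $b_g$ to $c^j$. It is therefore conjugate to $\varphi$ exactly when $p\mid j$. Thus $E$ has a ramification index equal to $p$, a contradiction. ∎

## 2. The isomorphism class of the kernel

**Theorem 2.1.** *For every hyperbolic curve $U$ over $k$, the kernel $N$ of $\mathrm{sp}$ is isomorphic to $O^{p'}(\widehat F_\omega)$, where $\widehat F_\omega$ is the free profinite group of countably infinite rank.*

*Proof.* The $A$-rank of $O^{p'}(\widehat F_\omega)$ is zero if $p\nmid|A|$ and countably infinite otherwise. We first show that $N$ has the same ranks. For an open subgroup $H\subset\Pi$, put $H_0=\mathrm{sp}^{-1}(H)$ and let $Y$ be the associated projective curve. Its genus $g_Y$ can be made arbitrarily large.

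*Suppose $p\nmid|A|$.* A homomorphism $N\to A$ extends to some $H_0$. By 0.1 the extension factors through $H$, so it is trivial on $N$.

*Suppose $A=\mathbf Z/p$.* The quotient $\mathrm{Hom}(H_0,\mathbf F_p)/\mathrm{Hom}(H,\mathbf F_p)$ embeds in $\mathrm{Hom}(N,\mathbf F_p)$. It has dimension at least $g_Y$, so the rank is infinite.

*Suppose $A$ is nonabelian, of order divisible by $p$.* Let $\ell\ne p$ be a prime and $G=A^\ell\rtimes\mathbf Z/\ell$ the wreath product. Take $g_Y$ large. By 1.1 there is a surjection $\varphi\colon H_0\to G$, trivial on inertia, which does not factor through $H$. Then $\varphi(N)$ is a nontrivial normal subgroup of $G$. It lies in $A^\ell$ by the first case, so it equals $A^\ell$. Since $\ell$ is arbitrary, the rank is infinite.

If $n\geq1$, then $\Gamma$ is free and 0.4 finishes the proof.

Let $n=0$. The order of $\Pi$ is divisible by $\ell^\infty$ for every prime $\ell$. For $\ell=p$, this holds because $X$ has an étale covering of positive $p$-rank [9]. Since $\Gamma$ is a Poincaré group of dimension $2$ at every prime, $N$ is projective. By 0.4, $N$ is isomorphic to a normal subgroup of a free profinite group. That subgroup has infinite index, because $N$ has no quotient $\mathbf Z/\ell$ for $\ell\neq p$ and so is not free. Mel'nikov's theorem applies again. ∎

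## 3. Multiplication by units and the Cartier operator

From now on $k=\overline{\mathbf F}_p$. In this section $g\ge2$ and $n\ge3$. Let $K$ be the function field of $X$ and $J$ its Jacobian. A *unit* is an invertible function on $U$. All points of $J(k)$ are torsion, so every divisor of degree zero on $S$ has a positive multiple which is the divisor of a unit.

**3.1.** Identify the characters $\pi_1(X)\to k^\times$ with the points $\eta\in J(k)$ of order prime to $p$. Let $L_\eta$ be the corresponding line bundle. For a divisor $E$ supported on $S$, put
$$V(\eta,E)=H^0(X,\Omega^1\otimes L_\eta(E)),\qquad W(\eta)=\bigcup_mV(\eta,mS).$$
We write $V(E)$ when $\eta$ is fixed.

The elements of $W(\eta)$ are eigenforms on the cyclic étale covering defined by $\eta$. Choose a point of this covering above each cusp $P$, and let $\mathrm{res}_P$ be the residue there. For $\eta\ne0$ and a subset $E\subset S$, the space $V(E)$ has dimension $g-1+|E|$. It is the subspace of $V(S)$ on which the residues outside $E$ vanish.

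The Cartier operator $C\colon W(p\eta)\to W(\eta)$ maps $V(p\eta,pE)$ into $V(\eta,E)$. It satisfies
$$C(h^p\omega)=h\,C\omega,\qquad \mathrm{res}_P\,C\omega=(\mathrm{res}_P\,\omega)^{1/p}.$$

We say that an assertion holds for *general* $\eta$ if there is a closed set $\Xi\subsetneq J$ such that it holds whenever no point $p^j\eta$ $(j\in\mathbf Z)$ lies in $\Xi$. We always include $0$ in $\Xi$. Finitely many such assertions hold simultaneously for general $\eta$.

**Lemma 3.2.** *For fixed $\Xi$, the proportion of $\eta\in J[p^r-1]$ with some $p^j\eta$ in $\Xi$ tends to $0$ as $r\to\infty$.*

*Proof.* Fix a projective embedding of $J$ and put $m=p^r-1$. Let $Z$ be a component of $\Xi$, of dimension $\delta<g$. Choose $\delta$ hyperplanes through $0$ which together cut $[m]Z$ in a finite set. Their inverse images under $[m]$ are numerically $m^2$ times a hyperplane section. Hence $Z$ contains at most $m^{2\delta}\deg Z$ points of $J[m]$.

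Each orbit under multiplication by $p$ has at most $r$ elements. The proportion is therefore $O(r/m^2)$. ∎

**3.3. The operators $T_h$.** Apply 0.2 with $D=(p-1)P$. For general $\eta$, all the maps
$$C\colon V(p^{j+1}\eta,P)\to V(p^j\eta,P)$$
are bijective. Taking residues shows that the same holds with $S$ in place of $P$.

For $\omega\in W(\eta)$, the form $C^m\omega$ has at most simple poles once $m$ is large. So there is a unique $e(\omega)\in V(S)$ such that a power of $C$ kills $\omega-e(\omega)$. The map $e$ is $k$-linear and preserves residues.

For $h\in\mathcal O(U)$, define an endomorphism of $V(S)$ by
$$T_h\omega=e(h\omega).$$
It depends linearly on $h$, and $\mathrm{res}_P\,T_h\omega=\mathrm{res}_P(h\omega)$ at every cusp $P$.

**Lemma 3.4.** *Let $u$ be a unit whose only pole is $P$. Let $Q$ be a zero or the pole of $u$, and let $Z$ be a cusp at which $u$ is invertible. For general $\eta$:*

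(i) *$T_u$ induces bijections $V(Q)\to V(P)$ and $V(Z+Q)\to V(Z+P)$.*

(ii) *If $Q\ne P$, some power of $T_u$ restricts on $V(Z+P+Q)$ to the projection onto $V(Z+P)$ along a line $kx$. Here $x\in V(P+Q)$ has nonzero residues at $P$ and $Q$, and $T_ux=0$.*

*Proof.* For large $f$, the divisor $D=p^fP-Q+\operatorname{div}u$ is effective of degree $p^f-1$. Put $\xi=p^{-f}\eta$ and $M=L_\xi(P)$. Multiplication by $u$ identifies $V(\eta,Q)$ with $H^0(\Omega^1\otimes M^{p^f}(-D))$.

By 0.2, the map $\omega\mapsto C^f(u\omega)$ is a bijection $V(\eta,Q)\to V(\xi,P)$ for general $\eta$. It equals $C^f\circ T_u$, which gives the first bijection. The second follows because $\mathrm{res}_Z\circ T_u=u(Z)\,\mathrm{res}_Z$.

If $Q\neq P$, then $T_u$ maps $V(Z+P+Q)$ onto $V(Z+P)$, so its kernel there is a line. That line has zero residue at $Z$, and by (i) it lies in neither $V(P)$ nor $V(Q)$. Again by (i), $T_u$ is an automorphism of $V(Z+P)$. This automorphism has finite order, because $k=\overline{\mathbf F}_p$. This proves (ii). ∎

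For distinct cusps $P,Z$, let $\mathcal M(P,Z)$ be the set of units with value $1$ at $Z$, a pole at $P$, and a zero at every other cusp.

**Lemma 3.5.** *Suppose that the units invertible at $Z$ generate the field $K$. There is a finite set $\mathcal F(P,Z)\subset\mathcal M(P,Z)$ with the following property. For general $\eta$ and every nonzero $y\in V(S)$, the vectors*
$$(T_u-T_{u'})y,\qquad u,u'\in\mathcal F(P,Z),$$
*span $V(P)$.*

*Proof.* These vectors lie in $V(P)$, since $u-u'$ vanishes at every cusp except $P$.

Let $\mathcal B=\mathcal O(X-P)$, and let $\mathcal A\subset\mathcal B$ be the $k$-algebra generated by $\mathcal M(P,Z)$. Then $\mathcal B$ is finite over $\mathcal A$. Up to a constant, every unit invertible at $Z$ is a ratio of two elements of $\mathcal M(P,Z)$. So $\mathcal A$ has fraction field $K$.

The differences $u-u'$ span a nonzero ideal $I$ of $\mathcal A$. Multiplying by the conductor, we find $b\ne0$ in $\mathcal B$ with $b\mathcal B\subset I$.

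Fix one $\eta$ for which 3.3 applies, and let $y\ne0$. Choose $m$ such that $p^m$ exceeds the order of every zero of $by$. For a local parameter $t$ we have $C^m(t^{p^m-1}dt)=dt$. Since $X-P$ is affine, it follows that $C^m(\mathcal B\,by)$ contains all sections of $\Omega^1\otimes L_{p^{-m}\eta}$ over $X-P$.

Given $\omega\in V(P)$, there is therefore $h\in b\mathcal B$ with $C^m(hy)=C^m\omega$, that is, $T_hy=\omega$. The operators $T_h$ with $h\in I$ form a finite-dimensional space. Hence a finite set $\mathcal F$ has the required property for this $\eta$.

Now take $p^f$ larger than the pole orders of the elements of $\mathcal F$, and put $M=L_{p^{-f}\eta}$. The property says that, for each nonzero $y\in H^0(\Omega^1\otimes M^{p^f}(S))$, the forms $C^f((u-u')y)$ span $H^0(\Omega^1\otimes M(P))$.

This condition makes sense for every $M\in J$. The two spaces are fibres of vector bundles on $J$, and the maps become bundle maps when written with the relative Frobenius. The line $ky$ ranges over a projective bundle, so the condition is open in $M$. It holds at one point, hence for general $\eta$. ∎

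## 4. Construction of a vanishing product

**Lemma 4.1.** *Every affine hyperbolic curve over $k$ has a connected tame covering, of genus at least $7$, with three cusps $P_1,P_2,P_3$ such that the units invertible at $P_1$ and $P_2$ generate its function field.*

*Proof.* Start with a tame covering of genus $g_0\ge2$ having at least three cusps, with function field $K_0$. Fix a cusp $P_0$ and a unit $u_0$, invertible at $P_0$, which is not a $p$-th power.

The extension $K_0/k(u_0)$ is separable, so it has finitely many intermediate fields. By Hurwitz's formula, those other than $K_0$ have genus less than $g_0$. Counting $\ell$-torsion points on the Jacobians, we find for each large prime $\ell$ an unramified cyclic extension $K/K_0$ of degree $\ell$ which does not come from an unramified extension of any of these proper subfields.

Let $K'\subset K$ be generated by the units which are invertible above $P_0$. The group $\mathrm{Gal}(K/K_0)$ preserves $K'$, and acts faithfully on it because it moves the divisors of such units. Hence $K=K'K_0$, and $K'$ is cyclic of degree $\ell$ over $K_0'=K'\cap K_0$.

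The field $K'_0$ contains $u_0$. So for large $\ell$ we have $[K_0:K_0']<\ell$, which forces $K'/K_0'$ to be unramified. By the choice of $K$, we get $K_0'=K_0$ and $K'=K$. Take $P_1,P_2$ above $P_0$, and any third cusp $P_3$. ∎

**Proposition 4.2.** *Suppose that $U$ itself has the properties in 4.1. For general $\eta$ there are a unit $u$ and an integer $f\geq1$ such that*
$$C^f\big(u\,V(\eta,S)\big)=0.$$

*Proof.* For $i\ne j$ in $\{1,2,3\}$, choose a unit $v_{ij}$ whose divisor is a positive multiple of $P_i-P_j$. Choose a unit $w$ with a pole at $P_2$ and zeros at all other cusps. Put $\mathcal F=\mathcal F(P_2,P_1)$ and $\mathcal F'=\mathcal F(P_3,P_2)$.

Let $\eta$ be general, so that 3.4 and 3.5 apply to these finitely many units. Their operators generate a finite semigroup $\Sigma$ of endomorphisms of $V(S)$. We show that $0\in\Sigma$.

Put $V=V(P_1+P_2)$ and $\rho=\mathrm{res}_{P_1}|_V$, so that $\ker\rho=V(P_2)$. Let $G$ be the finite group of automorphisms of $V$ induced by elements of $\Sigma$.

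By 3.4(ii), a power of $T_{v_{ij}}$ induces a projection $\pi_{ij}$ of $V(P_1+P_2+P_3)$ onto $\ker\mathrm{res}_{P_i}$, along a vector $x_{ij}\in V(P_i+P_j)$. It maps $V(P_i)$ bijectively onto $V(P_j)$.

*a) An element exchanging two hyperplanes.* The composite $s=\pi_{32}\pi_{21}\pi_{13}$ passes through
$$V(P_1+P_2)\to V(P_3+P_2)\to V(P_3+P_1)\to V(P_2+P_1),$$
and so belongs to $G$. It exchanges $V(P_1)$ and $V(P_2)$ and fixes their intersection pointwise. On $V(P_2)$ it agrees with $\pi_{21}$. Hence
$$(s-1)\,V(P_2)=k\,x_{21}.\tag{1}$$

*b) Transvections.* By 3.5, some $v\in\mathcal F'$ has $T_vx_{31}\ne0$. Let $\pi$ be the projection onto $V(P_2+P_3)$ attached to $v$ by 3.4(ii). Its kernel is a line in $V(P_1+P_3)$ different from $kx_{31}$.

The element $a=\pi_{31}\pi$ of $G$ is the identity on $\ker\rho$. It is not the identity on $V$, because the two kernels differ. Thus $a=1+y\otimes\rho$ with $y\ne0$. Put $\lambda=1+\rho(y)=\det a$.

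For $u\in\mathcal F$, the operator $T_u$ induces an element of $G$ preserving $\rho$, by 3.4(i). So $G$ contains
$$a_u=T_uaT_u^{-1}=1+T_uy\otimes\rho.$$
Since $\rho(T_uy)=\lambda-1$ for all $u\in\mathcal F$, we get
$$a_ua_{u'}^{-1}=1+\lambda^{-1}(T_u-T_{u'})y\otimes\rho .$$
By 3.5, $G$ therefore contains transvections with axis $V(P_2)$ whose centres span $V(P_2)$. Conjugating by $s$ gives the same for $V(P_1)$.

*c) The group generated by the transvections.* Let $G^+$ be the normal subgroup of $G$ generated by all its transvections.

By b), a $G^+$-stable subspace not contained in $V(P_2)$ contains $V(P_2)$, and so equals $V$. The same holds for $V(P_1)$. Thus every proper stable subspace lies in $V(P_1)\cap V(P_2)$.

Suppose such a subspace contained $z\ne0$. For $u\in\mathcal F$, its image under $T_u$ is again a proper stable subspace, so $T_uz\in V(P_1)$. But the differences of these vectors span $V(P_2)$, by 3.5. This is a contradiction, so $G^+$ is irreducible.

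The group $G^+$ contains transvections with the same axis and different centres, and $\dim V=g+1\ge7$. By 0.3, $G^+=SL(V')$ for a form $V'$ of $V$ over a finite field $F'$. Call a subspace *rational* if it is spanned by vectors of $V'$.

*d) A singular rational operator.* The hyperplanes $V(P_1)$ and $V(P_2)$ are axes of transvections in $G^+$, so they are rational.

Since $s$ normalizes $SL(V')$, it lies in $k^\times\cdot GL(V')$ by the Skolem–Noether theorem. It fixes the nonzero rational subspace $V(P_1)\cap V(P_2)$ pointwise, so in fact $s\in GL(V')$. By (1), the line $kx_{21}$ is rational.

Hence $\pi_{21}|_V$, the projection onto $V(P_1)$ along $kx_{21}$, is defined over $F'$.

*e) Conclusion.* Among the products of elements of $SL(V')$ and copies of $\pi_{21}|_V$, take one of least rank. Suppose it is nonzero. Its image then contains a nonzero vector of $V'$, which an element of $SL(V')$ moves into $kx_{21}$. Applying $\pi_{21}$ lowers the rank, a contradiction.

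So an element of $\Sigma$ kills $V$. Since $T_w$ maps $V(S)$ into $V$, we obtain units $u_0,\dots,u_{r-1}$ with
$$T_{u_{r-1}}\cdots T_{u_0}=0.$$

It remains to rewrite this in terms of $C$. A power of $C$ is a bijective semilinear endomorphism of $V(S)$, so $V(S)$ has a basis fixed by that power. In this basis, the matrices of the $T_{u_i}$ have entries in a finite field $F''$.

For $m$ sufficiently large and divisible, we have $C^m(u_i\omega)=T_{u_i}\omega$ for every $F''$-linear combination $\omega$ of the basis vectors. Take $f=rm$ and $u=\prod_iu_i^{p^{im}}$. Then $\omega\mapsto C^f(u\omega)$ kills the basis, hence all of $V(S)$. ∎

## 5. Consequences for the fundamental group

**Theorem 5.1.** *Let $U$ be an affine hyperbolic curve over $k=\overline{\mathbf F}_p$.*

(i) *There are an open subgroup $H\subset\Pi$ and a nontrivial character $\chi\colon H\to k^\times$ with $H^1(H,k(\chi))=0$.*

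(ii) *For every $\varepsilon>0$, $U$ has a connected tame covering whose $p$-rank is less than $\varepsilon$ times its genus.*

*Proof.* We may replace $U$ by the covering of 4.1. Let $w_1,\dots,w_{n-1}$ be a basis of $\Lambda=\mathcal O(U)^\times/k^\times$, and put
$$c=\max_P\sum_i|\operatorname{ord}_Pw_i|.$$

Fix $\delta>0$. By 3.2, choose $r$ such that 4.2 applies to all $\eta\in J[p^r-1]$ outside a set of proportion at most $\delta$. The conclusion of 4.2 persists when $f$ is increased. So we may take the same $f$ for all these $\eta$, divisible by $r$ and with $q=p^f\ge c$. Let $u_\eta$ be the corresponding units.

Call $\prod w_i^{b_i}$ a *digit* if $0\le b_i<q$ for all $i$. Up to a constant, $u_\eta=b_\eta t^q$ with $b_\eta$ a digit and $t$ a unit. Since $C^f(b_\eta\omega)=t^{-1}C^f(u_\eta\omega)$, the operator $C^fb_\eta$ kills $V(\eta,S)$.

Let $m\ge1$ and $w=\prod w_i^{a_i}$ with $0\le a_i<q^m-1$. Choose $z$ with $z^{1-q^m}=w$. The forms $z\omega$, for $\omega\in W(\eta)$, are the eigenforms of a character $\chi(\eta,w)$ of $\Pi$. They satisfy
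$$C^{fm}(z\omega)=z\,C^{fm}(w\omega).$$
As $(\eta,w)$ runs over $J[p^r-1]\times\Lambda/(q^m-1)\Lambda$, these characters form a finite group, and each occurs equally often. Let $Y_m$ be the smooth projective abelian covering defined by this group.

By Artin–Schreier theory and Serre duality, $\dim H^1(\Pi,k(\chi))$ is the dimension of the part of the space of holomorphic $\chi$-eigenforms on $Y_m$ on which $C^{fm}$ is bijective. These dimensions add up to the $p$-rank of $Y_m$.

If $z\omega$ is holomorphic, then $\operatorname{ord}_P\omega>-1-\operatorname{ord}_Pz$ at each cusp $P$. Since $|\operatorname{ord}_Pz|\le c$, we get $\omega\in V(\eta,cS)$. So each of the dimensions is at most $g-1+cn$ (at most $g-1+cn$ also for $\eta=0$, as $cn\geq1$). It is zero whenever $C^{fm}w$ kills $V(\eta,cS)$.

Expand $w=\prod_{j<m}b_j^{q^j}$ in digits. Then
$$C^{fm}w=(C^fb_{m-1})\cdots(C^fb_0).$$
Each factor preserves $V(\eta,cS)$, and the factor with digit $1$ maps it into $V(\eta,S)$. Hence the product kills $V(\eta,cS)$ as soon as the digit $1$ is followed somewhere by $b_\eta$. The proportion of $w$ for which this happens tends to $1$ as $m\to\infty$.

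For large $m$, therefore, $H^1$ vanishes for all the characters outside a set of proportion at most $2\delta$. This gives (i).

It also bounds the $p$-rank of $Y_m$ by $2\delta(g-1+cn)\deg(Y_m/X)$. The genus of $Y_m$ exceeds $(g-1)\deg(Y_m/X)$, and $c$ does not depend on $\delta$. This gives (ii). ∎

**Theorem 5.2.** *Let $U$ be an affine hyperbolic curve over $\overline{\mathbf F}_p$, and put $d=2g+n-1$. The least number of normal generators of $N$ in $\Gamma=\widehat F_d$ is $d-1$ if $\gamma>0$, and $d$ if $\gamma=0$.*

*More generally, a finite profinite presentation of $\Pi$ with $e$ generators has at least $e-1$ relations, and at least $e$ if $\gamma=0$.*

*Proof.* Let $F$ be free of rank $e$, and let $R$ be the kernel of a surjection $F\to\Pi$. Let $M$ be a finite simple $\mathbf F_p[\Pi]$-module. Since $H^2(\Pi,M)=0$ by 0.5, the inflation–restriction sequence gives
$$\dim\mathrm{Hom}_\Pi(R,M)=(e-1)\dim M+\dim M^\Pi-\dim H^1(\Pi,M).\tag{2}$$
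For the trivial module, the right side is $e-\gamma$. For any other $M$ it is at most $(e-1)\dim M$, with equality exactly when $H^1(\Pi,M)=0$.

We show that equality occurs. Take $H$ and $\chi$ as in 5.1(i), and let $F'$ be a finite field containing the values of $\chi$. Let $M$ be a simple quotient of the $\mathbf F_p[\Pi]$-module $\mathrm{Ind}_H^\Pi F'(\chi)$.

The module $M$ is nontrivial because $\chi\ne1$. The induced module has $H^1=0$ by Shapiro's lemma. Since $H^2(\Pi,-)=0$, it follows that $H^1(\Pi,M)=0$.

By 0.5 and (2), $R$ needs at least $\max(e-\gamma,e-1)$ normal generators.

Finally take $F=\Gamma$ and $R=N$. Simple modules of characteristic $\ell\ne p$ contribute nothing to 0.5, because $N$ has no quotient $\mathbf Z/\ell$ by 2.1. So the least number of normal generators is exactly $\max(d-\gamma,d-1)$. ∎

**Remarks 5.3.**

a) One would like 5.2 for all hyperbolic curves, and we have not proved this.

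For a projective curve, the question is whether $\pi_1(X)$ needs $2g-1$ relations on $2g$ generators when $\gamma>0$. It needs exactly $2g$ when $\gamma=0$. Raynaud's coverings [10] give a simple module with $\dim H^1<(g-1)\dim M$. For $\gamma>0$ this places the number between $g+1$ and $2g-1$, which decides only the case $g=2$. Our method needs nonconstant units, and so needs cusps.

For curves not defined over $\overline{\mathbf F}_p$, the differences of cusps need not be torsion and the operators $T_u$ need not have finite order. We do not know whether 5.1 and 5.2 remain true there.

b) The role of $p$-adic digits in the proof of 5.1 is classical for Fermat curves, through Stickelberger's theorem on Jacobi sums. Identifying a finite linear group from its transvections is a standard step in monodromy calculations; see for example [6].

## Bibliography

[1] A. Grothendieck, with two exposés by M. Raynaud, *Revêtements étales et groupe fondamental (SGA 1)*, Documents Mathématiques 3, SMF, 2003.

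[2] M. Asada, M. Matsumoto, T. Oda, Local monodromy on the fundamental groups of algebraic curves along a degenerate stable curve, *J. Pure Appl. Algebra* 103 (1995).

[3] P. Deligne, D. Mumford, The irreducibility of the space of curves of given genus, *Publ. Math. IHÉS* 36 (1969).

[4] S. Eberhard, Diameter of classical groups generated by transvections, *J. Algebra* (2024).

[5] H. Esnault, M. Shusterman, V. Srinivas, Finite presentation of the tame fundamental group, *Selecta Math.* 28 (2022).

[6] C. Hall, Big symplectic or orthogonal monodromy modulo $\ell$, *Duke Math. J.* 141 (2008).

[7] W. M. Kantor, Subgroups of classical groups generated by long root elements, *Trans. Amer. Math. Soc.* 248 (1979).

[8] A. Lubotzky, Pro-finite presentations, *J. Algebra* 242 (2001).

[9] M. Raynaud, Sections des fibrés vectoriels sur une courbe, *Bull. Soc. Math. France* 110 (1982).

[10] M. Raynaud, Revêtements des courbes en caractéristique $p>0$ et ordinarité, *Compositio Math.* 123 (2000).

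[11] L. Ribes, P. Zalesskii, *Profinite groups*, 2nd ed., Springer, 2010.

[12] M. Shusterman, Balanced presentations for fundamental groups of curves over finite fields, *Math. Res. Lett.* 29 (2022).

[13] A. Tamagawa, On the tame fundamental groups of curves over algebraically closed fields of characteristic $>0$, in *Galois groups and fundamental groups*, MSRI Publ. 41 (2003).

[14] A. Tamagawa, Finiteness of isomorphism classes of curves in positive characteristic with prescribed fundamental groups, *J. Algebraic Geom.* 13 (2004).

[15] P. Zalesskii, Profinite surface groups and the congruence kernel of arithmetic lattices in $SL_2(\mathbf R)$, *Israel J. Math.* 146 (2005).
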